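\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\usepackage[margin=1.3in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand*{\R}{\mathbb{R}}
\newcommand*{\E}{\mathbb{E}}
\newcommand*{\A}{\mathcal{A}}
\newcommand*{\HH}{\mathcal{H}}
\newcommand*{\abs}[1]{\lvert #1\rvert}
\newcommand*{\veps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\KL}{KL}
\newcommand*{\eqdef}{\stackrel{\text{\tiny def}}{=}}

\title{Isoperimetry for families of bounded VC-dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an isoperimetric inequality that holds for all members of a set family at once.
If the family has VC-dimension $d$, and its members have Gaussian measure at least $1/2$,
then a typical point is within distance $O(d^{3/4})$ of every member, whatever the ambient
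dimension. It follows that every family that extends the halfspaces with a fixed margin in $\R^n$
has VC-dimension $\Omega(n^{2/3})$, which answers a question of Alon, Hanneke, Holzman and Moran.
We also derive a waist inequality from Radon's lemma alone, and deduce
the weak Eckhoff conjecture for convexity spaces of bounded Helly number.
\end{abstract}

\section*{Introduction}
An isoperimetric inequality says that a large set has a large neighbourhood. The Kruskal--Katona
theorem is one example. Bukh \cite{bukh_kk} extended Lov\'asz's form of it to several dimensions,
in order to learn how much of convex geometry follows from Radon's lemma alone \cite{bukh_radon}.
Here we show that isoperimetry and Radon's lemma together yield approximate
versions of theorems that are normally proved by topology.

A set $Q$ is \emph{shattered} by a family $\A$ if every subset of $Q$ is of the form $A\cap Q$ with $A\in\A$.
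The \emph{VC-dimension} of $\A$ is the largest size of a shattered set. In this language, Radon's lemma
says that the halfspaces in $\R^d$ have VC-dimension at most $d+1$.

Let $\gamma$ be the standard Gaussian measure on $\R^n$. If $\gamma(A)\geq 1/2$, then a typical point is at
a bounded distance from $A$. For $M$ such sets the union bound puts a typical point within $O(\sqrt{\log M})$ of
all of them. Our main result replaces the size of the family by its VC-dimension.
Throughout, $c$, $C$ and the constants implicit in $O(\cdot)$ are positive and absolute.
\begin{theorem}\label{main_theorem}
Let $d\geq 1$ and $0<\beta\leq 1/2$. Suppose $\A$ is a finite family of Borel subsets of $\R^n$ of VC-dimension at most $d$,
and $\gamma(A)\geq \beta$ for every $A\in\A$. Then
\begin{equation*}
\int \max_{A\in\A}\dist(z,A)\,d\gamma(z)\leq C\left(d^{3/4}+\sqrt{d\ln(1/\beta)}\right).
\end{equation*}
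\end{theorem}
The bound depends on neither $n$ nor $\abs{\A}$. The usual covering argument does not give such a bound: it
approximates the members of $\A$ up to sets of small measure, and when $n$ is large a set of small measure can contain
a ball of huge radius around $z$.

Our first application is to halfspaces with a margin. Let $0<\kappa<1$. Say that a family $\HH$ of subsets
of the unit sphere $S^{n-1}$ \emph{extends the halfspaces with margin $\kappa$} if for every $u\in S^{n-1}$ and every finite
$Q\subset S^{n-1}$ some $H\in\HH$ contains all $q\in Q$ with $\langle q,u\rangle\geq\kappa$,
and no $q\in Q$ with $\langle q,u\rangle\leq-\kappa$. The prescribed parts of these sets shatter at most $1/\kappa^2$ points, regardless of $n$.
Alon, Hanneke, Holzman and Moran \cite{ahhm} asked whether the remaining points can be assigned so that
the VC-dimension is still bounded by a function of the margin. They cannot.
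\begin{theorem}\label{margin_theorem}
Every family that extends the halfspaces with margin $\kappa$ on $S^{n-1}$ has VC-dimension at least
$c\bigl((1-\kappa)n\bigr)^{2/3}$.
\end{theorem}
The closest results that we know of rest on the Borsuk--Ulam theorem. Hatami, Hosseini and Meng \cite{hhm} ruled out extensions by
halfspaces in a space of bounded dimension, and Blondal, Hatami, Hatami, Lalov and Tretiak \cite{bhhlt} ruled out extensions of bounded
Littlestone dimension. Chornomaz, Moran and Waknine \cite{cmw} tied the question to their notion of spherical dimension.

We turn to convexity. A \emph{convexity space} is a set $X$ with a family of \emph{convex} subsets that contains $\emptyset$ and $X$
and is closed under intersections. The hull $\conv P$ is the least convex set containing $P$.
Let $r_k$ be the least number such that any $r_k$ points, not necessarily distinct, can be split into $k$ parts whose hulls meet.
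The \emph{Radon number} is $r_2$. The \emph{Helly number} is the least $h$ such that every finite family of convex sets with no common point
has at most $h$ members with no common point. It is smaller than the Radon number \cite{levi}.
A \emph{halfspace} is a convex set with convex complement. The space is \emph{separable} if, whenever $K$ is convex and $x\notin K$,
some halfspace contains $x$ and misses~$K$.

Gromov's waist theorem \cite{gromov} implies that a continuous map $\R^n\to\R^d$ has a fibre that passes within $O(\sqrt d)$
of a typical Gaussian point. In a convexity space, hulls can take the place of continuity. Write $B(z,\Delta)$ for
the open ball, and for $f\colon\R^n\to X$ and $x\in X$ put
\begin{equation*}
\rho_x(z)\eqdef\inf\bigl\{\Delta>0 : x\in\conv f\bigl(B(z,\Delta)\bigr)\bigr\}.
\end{equation*}
\begin{theorem}\label{waist_theorem}
Suppose $X$ has Radon number at most $r$ and Helly number at most $h$, where $2\leq h\leq r$.
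For every Borel map $f\colon\R^n\to X$ with finitely many values there is an $x\in X$ such that
\begin{equation*}
\int\rho_x\,d\gamma\leq Ch^{3/2}\sqrt{r\ln h}.
\end{equation*}
If $X$ is separable, the right side can be replaced by $Cr^{3/4}$.
\end{theorem}
Eckhoff's conjecture that $r_k\leq (k-1)(r_2-1)+1$ was refuted by Bukh \cite{bukh_radon}, who used the multidimensional
Kruskal--Katona theorem to show that $r_k\leq c(r_2)k^2\log^2k$. P\'alv\"olgyi \cite{palvolgyi} improved this to $c(r_2)k$, with
$c(r_2)$ superexponential. Bounds polynomial in $r_2$ were proved for separable spaces in \cite{as,ks,chjl}.
The \emph{weak Eckhoff conjecture} asserts that $r_k=O(r_2k)$. Theorem~\ref{waist_theorem} gives it for all spaces
of bounded Helly number, separable or not.
\begin{theorem}\label{tverberg_theorem}
If $X$, $r$ and $h$ are as in Theorem~\ref{waist_theorem}, then $r_k\leq Ch^4(\ln h)^2\, rk$ for every $k$.
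\end{theorem}

\section*{Proof}
Let $\gamma_{y,\sigma}$ be the law of $y+\sigma z$, where $z$ has law $\gamma$. The plan is to show that an estimate
for the measures $\gamma_{y,\sigma}$, with $\sigma$ slightly less than $1$, implies the same estimate for $\gamma$ at a small additive
cost. Since distances scale with $\sigma$, the best possible estimate is then bounded in terms of itself.
Passing to narrower Gaussians with random centres is in the spirit of Eldan's stochastic localization \cite{eldan},
which Klartag \cite{klartag} applied to a waist problem.

We use four standard facts. In the last two, $\A$ is a finite family of Borel sets of VC-dimension at most $d$, and $\KL$ denotes relative entropy throughout.
\begin{enumerate}
\item[(G1)] If $F$ is $1$-Lipschitz and $s\geq 0$, then $\gamma\{F\geq\int F\,d\gamma+s\}\leq e^{-s^2/2}$ \cite{ledoux}.
\item[(G2)] If $\KL(\nu\|\gamma)<\infty$, then some Borel map $T$ takes $\gamma$ to $\nu$ and satisfies
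$\int\abs{T(u)-u}^2\,d\gamma(u)\leq 2\KL(\nu\|\gamma)$ \cite{talagrand}.
\item[(V1)] If $w_1,\dotsc,w_N$ are independent with law $\gamma$, then \cite[Chapter~8]{vershynin}
\begin{equation*}
\E\max_{A\in\A}\Bigl\lvert\tfrac1N\#\{j : w_j\in A\}-\gamma(A)\Bigr\rvert\leq C\sqrt{d/N}.
\end{equation*}
\item[(V2)] For $0<\eta<1$ one can split $\A$ into at most $(C/\eta)^d$ parts, each having a member $A^*$ with
$\gamma(A\triangle A^*)\leq\eta$ for all $A$ in that part \cite{haussler}.
\end{enumerate}

Fix $n$ and $d$. Put $D_{\A}(z)\eqdef\max_{A\in\A}\dist(z,A)$, with $D_\emptyset\eqdef 0$. This function is $1$-Lipschitz.
For $\lambda>0$ and $0<\beta<1$ let
\begin{equation*}
R_\lambda(\beta)\eqdef\sup_{\A}\ \frac1\lambda\ln\int e^{\lambda D_{\A}}\,d\gamma,
\end{equation*}
where $\A$ ranges over the finite families of VC-dimension at most $d$ whose members are Borel sets of measure at least $\beta$.
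All such sets meet any fixed ball of measure greater than $1-\beta$, so $R_\lambda(\beta)$ is finite.
By Jensen's inequality $R_\lambda(\beta)$ is nondecreasing in $\lambda$. Hence, if $\sigma\leq 1$ and $\A$ has VC-dimension at most $d$ and consists of sets
with $\gamma_{y,\sigma}(A)\geq\beta$, then rescaling gives
\begin{equation}\label{scaling}
\ln\int e^{\lambda D_{\A}}\,d\gamma_{y,\sigma}\leq\lambda\sigma R_{\lambda\sigma}(\beta)\leq\lambda\sigma R_\lambda(\beta).
\end{equation}

Choose an integer $N\geq 4$ with $N=O(d)$ for which the right side of (V1) is at most $1/10$.
Put $\veps\eqdef N^{-1/2}$ and $\sigma\eqdef\sqrt{1-\veps}$. The main step shrinks the Gaussian by the factor $\sigma$, at the price of
making the sets smaller.
\begin{lemma}\label{shrink_lemma}
For every $\lambda>0$ we have $R_\lambda(9/10)\leq\sigma R_\lambda(1/2)+7\veps\lambda+2/\lambda$.
\end{lemma}
\begin{proof}
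Let $\A$ be a nonempty family as in the definition of $R_\lambda(9/10)$, and write $D=D_{\A}$. Order $\A$, and let $A(z)$ be the first member
at distance $D(z)$ from $z$. Put $Z=\int e^{\lambda D}\,d\gamma$, and let $\nu$ have density $e^{\lambda D}/Z$ with respect to $\gamma$.
Take $T$ from (G2), let $u$ have law $\gamma$, and set $z=T(u)$. As $\ln Z\geq\lambda\E D(u)$,
\begin{equation*}
\KL(\nu\|\gamma)=\lambda\E D(z)-\ln Z\leq\lambda\E\abs{z-u}\leq\lambda\sqrt{2\KL(\nu\|\gamma)}.
\end{equation*}
Therefore $\E\abs{z-u}^2\leq 2\KL(\nu\|\gamma)\leq 4\lambda^2$.

Let $\xi,\xi'$ be standard Gaussian vectors independent of $u$ and of each other, and define
\begin{equation*}
y=\veps u+\sigma\sqrt{\veps}\,\xi,\qquad w=y+\sigma\xi'.
\end{equation*}
Then $u$ and $w$ are jointly Gaussian, each has law $\gamma$, and their covariance is $\veps I$. The same is true of
the pair $(\bar w,w_j)$, where $w_1,\dotsc,w_N$ are as in (V1) and $\bar w=N^{-1/2}(w_1+\dotsb+w_N)$. Thus
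\begin{equation*}
\Pr[w\in A(z)]=\E\,\frac1N\#\bigl\{j : w_j\in A(T(\bar w))\bigr\}\geq\frac{9}{10}-\frac1{10}.
\end{equation*}
The set $A(T(\bar w))$ depends on the sample, but this does not matter because (V1) is uniform over $\A$.
Given $u$ and $y$, the point $w$ has law $\gamma_{y,\sigma}$. So $\E\,\gamma_{y,\sigma}(A(z))\geq 4/5$, and by Markov's inequality
the pair $(z,y)$ lies in
\begin{equation*}
G\eqdef\bigl\{(a,b)\in\R^n\times\R^n : \gamma_{b,\sigma}(A(a))\geq 1/2\bigr\}
\end{equation*}
with probability at least $3/5$.

Next we replace $y$ by $y'=\veps z+\sigma\sqrt{\veps}\,\xi$. Given $u$, the vectors $y$ and $y'$ are Gaussian with the same covariance.
As $\sigma^2\geq 1/2$, the relative entropy of the law of $(z,y)$ with respect to that of $(z,y')$ is at most
\begin{equation*}
\frac{\veps^2\,\E\abs{z-u}^2}{2\sigma^2\veps}\leq 4\veps\lambda^2.
\end{equation*}
Any two probability measures satisfy $\mu(G)\ln(1/\mu'(G))\leq\KL(\mu\|\mu')+\ln 2$. Consequently
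\begin{equation}\label{goodprob}
\Pr[(z,y')\in G]\geq\exp(-7\veps\lambda^2-2).
\end{equation}

By the definition of $\nu$, the left side of \eqref{goodprob} equals $Z^{-1}\E\bigl[e^{\lambda D(u)}\mathbf 1_G(u,y)\bigr]$.
Let $\A_y=\{A\in\A : \gamma_{y,\sigma}(A)\geq 1/2\}$. If $(u,y)\in G$, then $A(u)\in\A_y$, and so $D(u)=D_{\A_y}(u)$.
Moreover, the conditional law of $u$ given $y$ is $\gamma_{y,\sigma}$. By \eqref{scaling} the left side of \eqref{goodprob} is
at most $Z^{-1}\exp\bigl(\lambda\sigma R_\lambda(1/2)\bigr)$. Taking logarithms proves the lemma.
\end{proof}

It remains to make the sets large again. Passing to their neighbourhoods would lose control of the VC-dimension.
Instead we group similar sets together, and pull each group back along a single map.
\begin{lemma}[Proof deferred to p.~\pageref{boost_proof}]\label{boost_lemma}
For $\lambda>0$ and $0<\beta\leq 1/2$,
\begin{equation*}
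R_\lambda(\beta)\leq R_\lambda(9/10)+C\sqrt{\ln(1/\beta)}+Cd\ln(1/\beta)/\lambda.
\end{equation*}
\end{lemma}
\begin{proof}[Proof of Theorem~\ref{main_theorem}]
Insert Lemma~\ref{boost_lemma} with $\beta=1/2$ into Lemma~\ref{shrink_lemma}. Since $R_\lambda(9/10)$ is finite, we obtain
\begin{equation*}
(1-\sigma)R_\lambda(9/10)=O(1+d/\lambda+\veps\lambda).
\end{equation*}
As $1-\sigma\geq\veps/2$ and $1/\veps=O(\sqrt d)$, this yields $R_\lambda(9/10)=O(\sqrt d+d^{3/2}/\lambda+\lambda)$.
Take $\lambda=d^{3/4}+\sqrt{d\ln(1/\beta)}$. One more use of Lemma~\ref{boost_lemma} shows that $R_\lambda(\beta)=O(\lambda)$.
Finally, $\int D_{\A}\,d\gamma\leq R_\lambda(\beta)$ by Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{margin_theorem}]
Let $\HH$ be such a family, and suppose its VC-dimension $d$ is finite. Clearly $d\geq 1$. Put $\theta=\sqrt{2(1-\kappa)}$, so that unit vectors at distance
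at most $\theta$ have inner product at least $\kappa$. Choose a finite $Q\subset S^{n-1}$ and a Borel map $\pi\colon\R^n\to Q$
such that $\pi(w)$ is within $\theta/2$ of $w/\abs{w}$ whenever $w\neq 0$. Consider the sets $\pi^{-1}(H)$ with $H\in\HH$,
together with their complements. There are finitely many of them, and by the Sauer--Shelah lemma their VC-dimension is $O(d)$.
Let $\A$ consist of those that have measure at least $1/2$.

Given $z\neq 0$, let $H\in\HH$ be the set provided for $u=z/\abs{z}$ and $Q$. If $\abs{w-z}<\theta\abs{z}/4$, then $w\neq 0$ and
$w/\abs{w}$ is within $2\abs{w-z}/\abs{z}<\theta/2$ of $u$, whence $\pi(w)\in H$. Thus $\pi^{-1}(H)$ contains $B(z,\theta\abs{z}/4)$.
In the same way it misses $B(-z,\theta\abs{z}/4)$. Either $\pi^{-1}(H)$ or its complement is in $\A$, so
\begin{equation*}
D_{\A}(z)+D_{\A}(-z)\geq\theta\abs{z}/4.
\end{equation*}
Integrating and applying Theorem~\ref{main_theorem}, we get $\theta\sqrt n=O(d^{3/4})$.
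\end{proof}

A general convexity space may have too few halfspaces for Theorem~\ref{main_theorem} to apply. In that case the role of (V1) is played
by a fractional Helly theorem. Holmsen and Lee \cite{hl} were the first to derive one from Radon's lemma. We need the following quantitative form, in which
\begin{equation*}
M\eqdef 2^{r\lceil\log_2h\rceil},\qquad\alpha\eqdef(2eM)^{-h}.
\end{equation*}
Note that $\ln(2h/\alpha)=O(hr\ln h)$.
\begin{lemma}[Proof deferred to p.~\pageref{helly_proof}]\label{helly_lemma}
Let $K$ be a random convex subset of $X$ that takes finitely many values. Suppose the probability that $h$ independent copies of $K$ have no common point
is at most $\alpha$. Then some point lies in $K$ with probability at least $1/2$.
\end{lemma}
\begin{proof}[Proof of Theorem~\ref{waist_theorem}]
Each function $\rho_x$ is either $1$-Lipschitz or identically infinite.
Fix $n$, and let $W$ be the supremum over all admissible $f$ of $\inf_x\int\rho_x\,d\gamma$. The choice $x=f(0)$ shows that $W\leq\sqrt n$. Put
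\begin{equation*}
\varsigma=\sqrt{1-1/h},\qquad s=\sqrt{2\ln(h/\alpha)},\qquad\Delta=\varsigma W+1+s,
\end{equation*}
and for a given $f$ let $K(z)=\conv f(B(z,\Delta))$.

Let $z_1,\dotsc,z_h$ be independent with law $\gamma$, and condition on their mean $y$. Each $z_j$ then has law $\gamma_{y,\varsigma}$.
By rescaling, some $x$ satisfies $\int\rho_x\,d\gamma_{y,\varsigma}\leq\varsigma W+1$. By (G1), the conditional probability that $x\notin K(z_j)$
is at most $\alpha/h$. Hence the sets $K(z_1),\dotsc,K(z_h)$ have no common point with probability at most $\alpha$.
Lemma~\ref{helly_lemma} supplies an $x'$ with $\gamma\{\rho_{x'}\leq\Delta\}\geq 1/2$, and (G1) applied to $-\rho_{x'}$ gives
$\int\rho_{x'}\,d\gamma\leq\Delta+2$. As $f$ was arbitrary, $W\leq\varsigma W+s+3$. Therefore $W\leq 2h(s+3)$, which proves the first bound.

Now suppose $X$ is separable. Consider the sets $V$ of values of $f$ with $\gamma(f^{-1}(V))>1-1/h$. Any $h$ of them meet, so their
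hulls have a common point $x$. If a halfspace $H$ contains $x$, then its complement is a convex set missing $x$, and so $\gamma(f^{-1}(H))\geq 1/h$.
Let $\A$ consist of these sets $f^{-1}(H)$. Halfspaces cannot shatter a set that has a Radon partition, so $\A$ has VC-dimension less than $r$.
If $\Delta'>D_{\A}(z)$, then $f(B(z,\Delta'))$ meets every halfspace containing $x$, and by separability its hull contains $x$.
Thus $\rho_x\leq D_{\A}$, and Theorem~\ref{main_theorem} with $\beta=1/h$ gives the second bound.
\end{proof}

To obtain Tverberg partitions we apply Theorem~\ref{waist_theorem} to a map whose values are centrepoints. The outcome is the next lemma, in which $[h]\eqdef\{1,\dotsc,h\}$.
\begin{lemma}[Proof deferred to p.~\pageref{array_proof}]\label{array_lemma}
There is an integer $m=O(h^4r\ln^2h)$ with the following property. For any points $p_{i,a}\in X$, where $1\leq i\leq m$ and $a\in[h]$, some
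point lies in $\conv\{p_{1,a_1},\dotsc,p_{m,a_m}\}$ for all but an $\alpha/h$ fraction of the vectors $(a_1,\dotsc,a_m)\in[h]^m$.
\end{lemma}
\begin{proof}[Proof of Theorem~\ref{tverberg_theorem}]
Split $2km$ given points into classes $P_1,\dotsc,P_m$ of size $2k$. Let $S$ consist of one uniformly random point from each class.
We can generate $h$ independent copies of $S$ in two stages. First draw independent uniform points $p_{i,a}\in P_i$ for $a\in[h]$. Then, independently for each $i$,
deal the points $p_{i,1},\dotsc,p_{i,h}$ to the $h$ copies in a uniformly random order. Given the first stage, the hull of each copy misses the point from
Lemma~\ref{array_lemma} with probability at most $\alpha/h$. So Lemma~\ref{helly_lemma} applies to $\conv S$, and some $x$ lies in $\conv S$ with probability at least $1/2$.

Partition the given points at random into $2k$ sets, each having one point in every class. On average at least $k$ of their hulls contain $x$.
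Fix $k$ such sets in one of the partitions, and add the unused points to any of them. This shows that $r_k\leq 2km$.
\end{proof}

\section*{Deferred lemmas}
\begin{proof}[Proof of Lemma~\ref{boost_lemma}]\label{boost_proof}
Let $\A$ be a nonempty family as in the definition of $R_\lambda(\beta)$. Split it by (V2) with $\eta=\beta/20$. The logarithm of the number of parts is $O(d\ln(1/\beta))$.

Fix a part $\mathcal B$, with its member $A^*$. The measure $\gamma(\,\cdot\mid A^*)$ has relative entropy at most $\ln(1/\beta)$ with respect to $\gamma$. Let $T$ be the map that (G2) provides for it,
and put $\ell=\sqrt{40\ln(1/\beta)}$. By Markov's inequality the set $U=\{w : \abs{T(w)-w}\leq\ell\}$ has measure at least $19/20$. For $A\in\mathcal B$ define
\begin{equation*}
A'\eqdef U\cap T^{-1}(A).
\end{equation*}
Since $\gamma(T^{-1}(A))=\gamma(A\mid A^*)\geq 1-\eta/\beta=19/20$, we have $\gamma(A')\geq 9/10$.
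If the family $\mathcal B'=\{A' : A\in\mathcal B\}$ shatters a set $Q$, then $Q\subset U$, the map $T$ is injective on $Q$, and $\mathcal B$ shatters $T(Q)$.
So $\mathcal B'$ has VC-dimension at most $d$. Every point of $A'$ is within $\ell$ of $A$, whence $D_{\mathcal B}\leq D_{\mathcal B'}+\ell$. It follows that
\begin{equation*}
\int e^{\lambda D_{\mathcal B}}\,d\gamma\leq\exp\bigl(\lambda R_\lambda(9/10)+\lambda\ell\bigr).
\end{equation*}
The lemma follows on summing over the parts, because $e^{\lambda D_{\A}}\leq\sum_{\mathcal B}e^{\lambda D_{\mathcal B}}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{helly_lemma}]\label{helly_proof}
We begin with Assouad's argument for dual shattering \cite{assouad}. Suppose that for each $J\subset[r]$ we are given disjoint convex sets $A_J$ and $B_J$.
We claim that one can pick a set from each pair so that the picked sets have no common point. Otherwise there are points
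\begin{equation*}
x_j\in\bigcap_{J\ni j}A_J\cap\bigcap_{J\not\ni j}B_J\qquad\text{for }j\in[r].
\end{equation*}
For every $J$ the hulls of $\{x_j : j\in J\}$ and $\{x_j : j\notin J\}$ lie in $A_J$ and $B_J$ respectively. So these $r$ points have no Radon partition, a contradiction.

Next we show that, given $2^{rt}$ finite families of convex sets, each with no common point, one can select at most $\lceil h/2^t\rceil$ members from each family
so that the selected sets have no common point. For $t=0$ this is the definition of the Helly number. Given $2^{r(t+1)}$ families, divide them into $2^r$ equal groups,
and make such a selection in each group. Split the selection of each group into two halves, each having at most $\lceil h/2^{t+1}\rceil$ members of any one family.
The intersections of the two halves are disjoint convex sets, where an empty half is given the intersection $X$. The claim picks one half in each group, and this completes the induction.
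With $t=\lceil\log_2h\rceil$ and one more use of the Helly number, we conclude that among any $M$ such families there are $h$ sets, from $h$ distinct families, with no common point.

Suppose now that every point lies in $K$ with probability less than $1/2$. Give each value of $K$ a capacity equal to its probability.
As long as the values with positive remaining capacity have no common point, choose an $h$-tuple of them with no common point, allowing repetitions.
Assign to the tuple the largest weight that can be subtracted from the capacities of its entries, counted with multiplicity, and subtract it.
Each round exhausts a value, so the process stops. The values that are not exhausted then have a common point, and so their total probability is less than $1/2$.
Hence the total weight exceeds $1/(2h)$. Normalizing the weights, we obtain a random $h$-tuple with no common point in which
each value $L$ occurs on average at most $2h\Pr[K=L]$ times.

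Take $M$ independent copies of this tuple. There is always a way to choose $h$ of the copies, and an entry from each, so that these entries have no common point.
The expected number of ways is at most $\binom Mh(2h)^hq$, where $q$ is the probability that $h$ independent copies of $K$ have no common point.
As $\binom Mh<(eM/h)^h$, it follows that $q>(2eM)^{-h}=\alpha$, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{array_lemma}]\label{array_proof}
Put $L=\ln(2h/\alpha)$. By Theorem~\ref{waist_theorem} and (G1) there is a $\Delta=O(h^{3/2}\sqrt{r\ln h})$ such that every admissible map, in every dimension,
has a point $x$ with $\gamma\{\rho_x\geq\Delta\}\leq e^{-L}$. Let
\begin{equation*}
\tau=(2\ln h)^{-1/2},\qquad b=8\Delta^2/\tau^2,
\end{equation*}
and let $m$ be the least integer exceeding both $8(h+1)b$ and $32L$.

Regard $y\in\R^{mh}$ as a matrix with $m$ rows of length $h$. Let $a_i(y)$ be the position of the largest entry in row $i$, taking the first in case of a tie.
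The \emph{gap} of a row is the difference between its two largest entries. Put $S(y)=\{p_{i,a_i(y)} : 1\leq i\leq m\}$, and let $Q(y)$ be the multiset of the points $p_{i,a_i(y)}$
taken over the rows with gap greater than $\tau/2$. By the definition of the Helly number, every nonempty finite multiset $Q$ has a \emph{centrepoint}, which lies in every convex set
that misses fewer than $\abs{Q}/h$ points of $Q$. Fix one for each multiset, and let $f(y)$ be the centrepoint of $Q(y)$, or $p_{1,1}$ if $Q(y)$ is empty.
Let $x$ be the point provided for this map $f$.

Suppose $z$ has at least $m/8$ rows with gap at least $\tau$, and let $y\in B(z,\Delta)$. At most $b$ rows of $y-z$ have length at least $\tau/\sqrt8$.
In every other row the difference of any two entries changes by less than $\tau/2$ in passing from $z$ to $y$. Hence $\abs{Q(y)}\geq m/8-b>hb$, and all but at most $b$ points of $Q(y)$
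belong to $S(z)$. So $f(y)\in\conv S(z)$. If in addition $\rho_x(z)<\Delta$, we conclude that $x\in\conv S(z)$.

Now let $z$ have law $\gamma$, so that $(a_1(z),\dotsc,a_m(z))$ is uniform in $[h]^m$. Let $g_1,\dotsc,g_h$ be the entries of a row, and let $g$ be their maximum, which has mean at most $\sqrt{2\ln h}$.
Shifting $g_1$ by $\tau$ and using Jensen's inequality, we see that the gap is at least $\tau$ with probability
\begin{equation*}
h\Pr\bigl[g_1\geq\tau+\max_{a>1}g_a\bigr]=\E\,e^{-\tau g-\tau^2/2}\geq e^{-1-1/(4\ln 2)}>1/4.
\end{equation*}
By Hoeffding's inequality, the probability that fewer than $m/8$ rows have such a gap is at most $e^{-m/32}\leq e^{-L}$. Altogether $x\notin\conv S(z)$ with probability at most $2e^{-L}=\alpha/h$.
\end{proof}

\section*{Concluding remarks}
We do not know the right exponent in Theorem~\ref{main_theorem}. Halfspaces through the origin in $\R^d$ show that $3/4$ cannot be lowered past $1/2$.
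The exponent $1/2$ would raise the bound of Theorem~\ref{margin_theorem} to the order $n$, which ordinary halfspaces attain.
Theorem~\ref{margin_theorem} also says nothing when $1-\kappa$ is below $1/n$. The version of the question in which $\kappa$ may tend to $1$ arbitrarily fast,
which arises from the spherical dimension of \cite{cmw}, is not settled here.

For bounded $h$ the order $\sqrt r$ in Theorem~\ref{waist_theorem} is best possible. Axis-parallel boxes in dimension $2^n$ have Helly number $2$ and Radon number $O(n)$.
For the map that sends $z\in\R^n$ to $(\langle s,z\rangle)_{s\in\{\pm1\}^n}$ we have $\lVert z-z'\rVert_1\leq\sqrt n\,(\rho_x(z)+\rho_x(z'))$ for all $x$, $z$ and $z'$,
so $\int\rho_x\,d\gamma\geq c\sqrt n$. The same bound holds after truncating and rounding the map to finitely many values.
We have not determined the correct dependence on $h$ in Theorems \ref{waist_theorem} and~\ref{tverberg_theorem}, and our method has no bearing on the sharp
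multidimensional Kruskal--Katona problem posed in \cite{bukh_kk}.

\end{document}
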